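\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{result}{Result}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}[lemma]{Claim}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\conf}[2]{\langle #1,#2\rangle_\pi}

\title{Polynomial Lower Bounds for Distributed $(\Delta+1)$\\ List and Correspondence Coloring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The greedy algorithm colors a graph of maximum degree $\Delta$ whenever each vertex has $\Delta+1$ colors to choose from. It does so even if the vertices have different lists (\emph{list coloring}), and even if each edge has its own matching of forbidden color pairs (\emph{correspondence coloring}). How much of the sequential behavior of this algorithm is unavoidable? In the LOCAL model of distributed computing, $\Ot(\sqrt\Delta)+O(\log^* n)$ rounds suffice for both problems, whereas the only lower bound in the literature is Linial's $\Omega(\log^* n)$.

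We prove lower bounds that are polynomial in $\Delta$. In particular, we show that:
\begin{itemize}
\item Correspondence coloring with $\Delta+1$ colors requires $\Omega(\min\{\sqrt{\Delta/\log\Delta},\log_\Delta n\})$ deterministic rounds. Thus the dependence on $\Delta$ in the algorithm of Fraigniaud, Heinrich and Kosowski [FOCS 2016] is \emph{optimal} up to polylogarithmic factors.
\item List coloring with lists of size $\Delta+1$, or even $\Delta^{1+c}$, requires $\Omega(\min\{\Delta^c,\log_\Delta n\})$ deterministic rounds, for an absolute constant $c>0$. Here the colors are arbitrary integers.
\end{itemize}
As a function of $n$ alone, both problems require $\Omega(\log n/\log\log n)$ deterministic rounds, already on forests. The first also requires $\Omega(\log\log n/\log\log\log n)$ randomized rounds.

Both proofs force a fast algorithm to claim, at most vertices, a set of many colors that is protected from nearly all neighbors. We then exhibit inputs on which such sets must collide.
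\end{abstract}

\section{Introduction}

Vertex coloring with $\Delta+1$ colors, maximal independent set (MIS) and maximal matching are all solved by one greedy pass over the graph. In restricted models of computation they behave quite differently. Assadi, Chen and Khanna~\cite{ACK19} replaced the greedy coloring algorithm by a non-adaptive reduction to list coloring. This gave single-pass streaming, sublinear-time and constant-round massively parallel algorithms, and they separated coloring from MIS and maximal matching in the first two models. In these models, coloring does not need a long chain of dependent decisions.

We study the corresponding question in the LOCAL model, where the vertices communicate with their neighbors in synchronous rounds. All three problems can be solved in $f(\Delta)+O(\log^* n)$ rounds, and the best possible $f$ measures how long a chain of decisions is needed. For MIS and maximal matching it is $\Theta(\Delta)$~\cite{BBHORS21}. For coloring, Fraigniaud, Heinrich and Kosowski~\cite{FHK16} achieved $f(\Delta)=\Ot(\sqrt\Delta)$. Like the greedy algorithm, theirs handles arbitrary lists of size $\Delta+1$, and also arbitrary matchings of forbidden color pairs on the edges. The only lower bound in the literature for any of these coloring problems is $\Omega(\log^* n)$~\cite{Lin92}, which is consistent with $f$ being constant. This leaves the following question:
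\begin{quote}
\emph{Does distributed coloring with $\Delta+1$ choices per vertex require a number of rounds that is \textbf{polynomial} in $\Delta$?}
\end{quote}
We show that it does for list coloring and for correspondence coloring. For the latter we determine the exact exponent.

\subsection{Our Contributions}

\emph{Correspondence Coloring.} In $q$-correspondence coloring~\cite{DP18}, each edge $uv$ carries a permutation $\pi_{uv}$ of $[q]$, with $\pi_{vu}=\pi_{uv}^{-1}$. Each vertex $u$ must choose $c_u\in[q]$ so that $\pi_{uv}(c_u)\ne c_v$ on every edge. This is the conflict coloring problem of~\cite{FHK16} with conflict degree one.

\begin{result}\label{res:dp}
Deterministic $q$-correspondence coloring with $q\ge\Delta+1$ requires
\[
\Omega\Big(\min\Big\{\frac{\Delta}{\sqrt{q\log q}},\ \log_\Delta n\Big\}\Big)
\]
rounds. For randomized algorithms the same holds with $\log_\Delta\log n$ in place of $\log_\Delta n$.
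\end{result}

Take $q=\Delta+1$. Setting $\Delta=\lceil\log^3 n\rceil$ gives a deterministic lower bound of $\Omega(\log n/\log\log n)$. Setting $\Delta=\lceil(\log\log n)^3\rceil$ gives a randomized lower bound of $\Omega(\log\log n/\log\log\log n)$.

\smallskip
\emph{List Coloring.} In $q$-list coloring, each vertex receives a set of $q$ positive integers and must choose one of them, differently from all its neighbors. This is easier than correspondence coloring, because the colors have global names and a global order. We show that it is still polynomially hard.

\begin{result}\label{res:list}
There is a constant $c>0$ such that deterministic $q$-list coloring with $\Delta+1\le q\le\Delta^{1+c}$ requires $\Omega(\min\{\Delta^c,\log_\Delta n\})$ rounds.
\end{result}

In particular, $(\Delta+1)$-list coloring has no deterministic algorithm with $\Delta^{o(1)}+O(\log^* n)$ rounds, and it requires $\Omega(\log n/\log\log n)$ deterministic rounds.

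\paragraph{Optimality of Our Lower Bounds.}
Result~\ref{res:dp} is tight, up to polylogarithmic factors in $\Delta$, at both ends of its range. The algorithms of~\cite{FHK16} take $\Ot(\sqrt\Delta)+O(\log^* n)$ rounds for $q=\Delta+1$, and $O(\log^* n)$ rounds for some $q=O(\Delta^2\log\Delta)$. In terms of $n$, both $(\Delta+1)$ problems reduce to MIS and so take $\Ot(\log^{5/3}n)$ deterministic rounds~\cite{GG24}. Their deterministic complexity is therefore $\log^{\Theta(1)}n$.

\paragraph{Perspective: What Remains Open.}
Our theorems do not cover the case in which every list equals $\{1,\dots,\Delta+1\}$. The exponent in Result~\ref{res:list} is small. Its proof also uses Ramsey's theorem, so the hard lists consist of very large integers, and it gives no new bound for a color space of size $\mathrm{poly}(n)$. Result~\ref{res:dp} has no such caveat.

Both results restrict how a faster algorithm for the common palette could work. To get polynomially below $\sqrt\Delta$, it must use the fact that colors mean the same thing on different edges. To reach $\Delta^{o(1)}$, it must also use a bound on the size of the color space.

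\subsection{Our Techniques}

For an edge $uv$ and a color $c$, consider a game in which the input is revealed layer by layer on the two sides of the edge. We call $c$ \emph{blocked} for $u$ if the player who controls the side of $v$ can prevent $u$ from choosing $c$. Of two conflicting colors, at least one is always blocked.

For Result~\ref{res:dp}, we run the algorithm on a graph of high girth and interfere with the execution. Whenever a few colors are about to stop being blocked at a vertex, we cut one incident edge for each of them and use it to keep that color blocked. Hall's theorem shows that this is possible until about $\sigma=\Delta/r$ colors have been treated, where $r$ is the number of rounds. The vertex must output some color, so it does reach $\sigma$ such colors. Colors treated in the same round at the two ends of an edge cannot conflict, except on a few edges. For random permutations, a union bound rules this out once $\sigma^2\gg q\log q$.

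For lists, Ramsey's theorem leaves the algorithm with only the order of the colors. This is still useful to it. An interval of one list corresponds to an interval of the other, so intervals collide far less often than generic sets do. We therefore use the minimax theorem to associate with each vertex a random process that gradually selects its color. This process must narrow its list through nested intervals, without large jumps. We find two neighbors that do so on the same schedule. We then overlap their lists so that one vertex is ahead of the other in the first half of the schedule and behind it in the second half. This lets us extract from the two processes sets of colors that cross each other, like a row and a column of a matrix, and such sets collide too often.

\subsection{Related Work}

After~\cite{FHK16}, the upper bounds were simplified and sharpened in~\cite{BEG18,MT20}. Recently, Fuchs and Kuhn~\cite{FK26} obtained $O(\sqrt\Delta\log(1+C/\Delta)+\log^* n)$ rounds for lists from a color space of size $C$. The closest lower bound is that of Hefetz, Kuhn, Maus and Steger~\cite{HKMS16}. They proved that $(\Delta+1)$-coloring takes $\Omega(\Delta^{1/3})$ rounds in a weaker model, in which a vertex sees only the \emph{set} of messages sent by its neighbors. In LOCAL itself, $\Omega(\log_\Delta n)$ bounds are known for coloring problems that the greedy algorithm does not solve, such as $\Delta$-coloring~\cite{BFH16,CKP19,BBKO22}. For MIS, Khoury and Schild~\cite{KS26} recently proved a randomized lower bound of $\Omega(\log n/\log\log n)$.

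Several of our ingredients come from earlier work. Removing one layer of a view at a time is round elimination~\cite{Lin92,BFH16,Bra19}, which was carried out on a fixed host graph in~\cite{BBBO24}. The blocking game is a variant of Marks' determinacy method~\cite{Mar16,BCG22}. Hall's theorem is used with round elimination for $\Delta$-coloring in~\cite{BBKO22}. A union bound over random correspondences appears in~\cite{Ber16}. Order invariance through Ramsey's theorem is from~\cite{NS95}, and the passage to randomized algorithms is from~\cite{CKP19}. The advantage gained from alternating who is ahead is inspired by lower bounds for two-party random selection~\cite{GGL98} and by Kitaev's product bound for coin flipping.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Notation.} We write $[k]=\{1,\dots,k\}$ and $x_+=\max(x,0)$. The symbol $\log$ denotes the base-two logarithm. For a vertex $u$, let $B_t(u)$ be the set of vertices within distance $t$ of $u$. Let $E_t(u)$ be the set of edges with an endpoint in $B_{t-1}(u)$, where $E_0(u)=\emptyset$. Throughout, $\Delta$ is larger than a suitable absolute constant.

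\paragraph{The Model.} The vertices have distinct identifiers from $[n]$. Initially a vertex knows $n$, the degree bound $\Delta$, its identifier and those of its neighbors. It also knows its list, or the permutations on its edges. Messages and local computation are unbounded. A randomized algorithm must be correct with probability at least $1-1/n$ on every input.

\subsection{The Host Graph}

Both proofs take place on one fixed graph, and only the permutations or lists vary. The following lemma is proved by a standard argument in Appendix~\ref{app:host}.

\begin{lemma}\label{lem:host}
For every $r\ge1$ there is a graph $H$ with $N=\Delta^{2r+2}$ vertices, maximum degree at most $\Delta$ and girth greater than $2r+2$ that has the following property. Whenever a set of at least $N/2$ vertices is partitioned into at most $K\le\sqrt\Delta$ classes, at least $N\Delta/(100K)$ edges have both endpoints in the same class.
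\end{lemma}

Suppose that a deterministic $T$-round algorithm is correct on all $n$-vertex forests of maximum degree at most $\Delta$. Put $r=T+1$, assume $N\le n$, and run the algorithm on $H$ with parameter $n$. For every edge $uv$, the edges $E_r(u)\cup E_r(v)$ form a tree. Neither $u$ nor $v$ can distinguish $H$ from this tree padded with isolated vertices, so their outputs do not conflict.

We thus obtain an \emph{$r$-local rule} on $H$. By this we mean a rule that colors $H$ correctly on every input, and in which the color of $u$ depends only on the permutations on $E_r(u)$, or on the lists on $B_r(u)$.

\section{A Tight Lower Bound for Correspondence Coloring}\label{sec:dp}

This section establishes Result~\ref{res:dp} in the following form.

\begin{theorem}\label{thm:dp}
Let $q\ge\Delta+1$. If a deterministic $T$-round algorithm solves $q$-correspondence coloring on all $n$-vertex forests of maximum degree at most $\Delta$, then
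\[
T+1\ \ge\ \frac1{900}\min\Big\{\frac{\Delta}{\sqrt{q\log q}},\ \log_\Delta n\Big\}.
\]
For randomized algorithms the same holds with $\log_\Delta\log n$ in place of $\log_\Delta n$.
\end{theorem}

Fix an $r$-local rule on $H$ with $r\le\sqrt\Delta$, and let $\sigma:=\lfloor\Delta/(400r)\rfloor\ge\Delta/(800r)$. The proof revolves around the following object.

\begin{definition}[Certificate]
A \emph{certificate} consists of a set $U$ of at least $N/2$ vertices and, for each $u\in U$:
\begin{itemize}
\item pairwise disjoint sets $S_1(u),\dots,S_r(u)\subseteq[q]$ of total size exactly $\sigma$;
\item a set of at most $2\sigma$ incident edges, said to be \emph{marked} by $u$.
\end{itemize}
It is \emph{valid} for an input $\pi$ if $\pi_{uv}(S_t(u))\cap S_t(v)=\emptyset$ for all $t\in[r]$ and all edges $uv$ inside $U$ that are marked by neither endpoint.
\end{definition}

In Part One we define blocked colors. In Part Two we use them to show that every input has a valid certificate. In Part Three we show that some input has none if $r$ is small.

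\subsection{Part One: Blocked Colors}

A \emph{$t$-view of a vertex} $u$ is an assignment of permutations to $E_t(u)$. A \emph{$t$-view of an edge} $uv$ is an assignment of permutations to $E_t(u)\cap E_t(v)$. By the girth of $H$, for $t<r$ we have
\[
E_{t+1}(u)\cap E_{t+1}(v)=E_t(u)\cup E_t(v)\cup\{uv\}.
\]
As $v$ ranges over the neighbors of $u$, these sets cover $E_{t+1}(u)$ and intersect pairwise in $E_t(u)$. Hence, to extend a $t$-view $V$ of $u$ to a $(t+1)$-view, we choose independently for each incident edge a $(t+1)$-view of that edge that extends $V$.

\begin{definition}[Blocked color]
Let $e$ be a $t$-view of the edge $uv$ and let $c\in[q]$.
\begin{itemize}
\item If $t=r$, then $e$ \emph{blocks $c$ for $u$} if no $r$-view of $u$ that extends $e$ has output $c$.
\item If $t<r$, then $e$ \emph{blocks $c$ for $u$} if every $t$-view of $u$ that extends $e$ can be extended to a $(t+1)$-view of $uv$ that blocks $c$ for $u$.
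\end{itemize}
\end{definition}

\begin{lemma}\label{lem:duality}
Let $e$ be a $t$-view of $uv$ with $1\le t\le r$, and let $\pi_{uv}$ be the permutation it assigns to $uv$. For every $c\in[q]$, the view $e$ blocks $c$ for $u$ or blocks $\pi_{uv}(c)$ for $v$.
\end{lemma}
\begin{proof}
We use downward induction on $t$. Let $t=r$ and suppose that neither color is blocked. Then $e$ extends to an $r$-view of $u$ with output $c$, and to an $r$-view of $v$ with output $\pi_{uv}(c)$. These views agree where both are defined, so they are part of a single input. The rule fails on that input, a contradiction.

Now let $t<r$, and suppose that $e$ does not block $c$ for $u$. Then some $t$-view $V$ of $u$ extends $e$ and has no extension that blocks $c$ for $u$. Let $V'$ be any $t$-view of $v$ that extends $e$. The union $V\cup V'$ is a $(t+1)$-view of $uv$ that does not block $c$ for $u$. By induction it blocks $\pi_{uv}(c)$ for $v$. Since $V'$ was arbitrary, $e$ blocks $\pi_{uv}(c)$ for $v$.
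\end{proof}

Given a $t$-view $V$ of $u$, we say that $c$ is \emph{blocked on $uv$ in $V$} if the $t$-view of $uv$ contained in $V$ blocks $c$ for $u$. A \emph{matching} of a set $S$ of colors in $V$ assigns to each $c\in S$ a different edge at $u$ on which $c$ is blocked. We call $u$ \emph{good} if every set of at most $\sigma$ colors has a matching in the (empty) $0$-view of $u$.

\begin{claim}\label{clm:good}
At least $N/2$ vertices are good.
\end{claim}
\begin{proof}
Let $u$ be a vertex that is not good. By Hall's theorem, it has a color $c_u$ that is blocked on fewer than $\sigma$ edges in its $0$-view. Let $uv$ be an edge between two such vertices, and take a $1$-view of $uv$ with $\pi_{uv}(c_u)=c_v$. By Lemma~\ref{lem:duality}, this view blocks $c_u$ for $u$ or $c_v$ for $v$. By definition, the $0$-view of $uv$ then does the same.

The vertices that are not good therefore span at most $\sigma N<N\Delta/100$ edges. By Lemma~\ref{lem:host} with $K=1$, there are fewer than $N/2$ of them.
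\end{proof}

\subsection{Part Two: Constructing a Certificate}

\begin{lemma}\label{lem:certificate}
Every input $\pi$ has a valid certificate.
\end{lemma}
\begin{proof}
Let $U$ be the set of good vertices. For $t=0,\dots,r$ we construct a $t$-view $V_t(u)$ of every vertex $u$, each extending the previous one. These views need not come from a common input.

A good vertex $u$ also keeps a set $R(u)$ of at most $\sigma$ colors, initially empty. It \emph{uses} a different incident edge for each color in $R(u)$. The other vertices never use an edge. An edge is \emph{live} if neither endpoint has used it. We maintain three invariants, the last two for good vertices only.
\begin{enumerate}
\item[(I1)] If $uv$ is live, then $V_t(u)$ and $V_t(v)$ contain the same $t$-view of $uv$. For $t\ge1$, this view assigns the input permutation $\pi_{uv}$ to $uv$.
\item[(I2)] In $V_t(u)$, each $c\in R(u)$ is blocked on the edge that $u$ uses for $c$.
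\item[(I3)] Every $S\subseteq[q]\setminus R(u)$ with $|S|\le\sigma-|R(u)|$ has a matching in $V_t(u)$ into edges that $u$ has not used.
\end{enumerate}
They hold for $t=0$ by the definition of a good vertex. For $t\ge1$, we obtain $V_t(u)$ from $V_{t-1}(u)$ in two steps.

\emph{Step 1: default extensions.} The vertex $u$ chooses a $t$-view of each incident edge $uv$ that extends $V_{t-1}(u)$.
\begin{itemize}
\item If $uv$ is live, it takes the union of $V_{t-1}(u)$, $V_{t-1}(v)$ and $\pi_{uv}$. This is well defined by (I1).
\item If $u$ uses $uv$ for a color $c$, it takes an extension that blocks $c$ for $u$. One exists by (I2) and the definition of blocking.
\item Otherwise it takes any extension.
\end{itemize}

\emph{Step 2: corrections at a good vertex.} Write $R=R(u)$. For a set $S$ of colors, let $\Gamma(S)$ be the set of edges not used by $u$ whose default extension blocks some color of $S$ for $u$. Call a pair $(S,M)$ \emph{admissible} if
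\begin{itemize}
\item $S\subseteq[q]\setminus R$ and $|S|\le\sigma-|R|$;
\item $M$ is the image of a matching of $S$ in $V_{t-1}(u)$ into edges not used by $u$;
\item $|\Gamma(S)\setminus M|\le|S|$.
\end{itemize}
The pair $(\emptyset,\emptyset)$ is admissible. Choose an admissible pair with $|S|$ as large as possible. For each $c\in S$, the vertex $u$ starts using the edge matched to $c$. On that edge it replaces the default extension by one that blocks $c$ for $u$. It then sets $S_t(u):=S$, adds $S$ to $R(u)$, and marks the at most $2|S|$ edges of $M\cup\Gamma(S)$. The chosen edge views together form $V_t(u)$.

Invariants (I1) and (I2) are preserved by construction. Suppose that (I3) fails. By Hall's theorem there is a nonempty set $S'$, disjoint from $R\cup S$, such that
\[
|S'|\le\sigma-|R|-|S|\qquad\text{and}\qquad|\Gamma(S')\setminus M|<|S'|.
\]
By (I3) at time $t-1$, the set $S\cup S'$ has a matching in $V_{t-1}(u)$ into edges that were then unused by $u$. Start from the matching of $S$ and apply augmenting paths. This gives such a matching of $S\cup S'$ whose image $M'$ contains $M$. Now
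\[
|\Gamma(S\cup S')\setminus M'|\le|\Gamma(S)\setminus M|+|\Gamma(S')\setminus M|\le|S|+|S'|.
\]
So $(S\cup S',M')$ is admissible, contrary to the choice of $S$. This proves (I3).

Consider a good vertex $u$ at time $r$, and let $c$ be the output of the rule on $V_r(u)$. Then $c$ is blocked on no edge in $V_r(u)$. By (I2), $c\notin R(u)$. Since $\{c\}$ has no matching, (I3) forces $|R(u)|=\sigma$. Thus the sets $S_t(u)$ are disjoint and have total size $\sigma$, and $u$ has marked at most $2\sigma$ edges. By Claim~\ref{clm:good}, we have a certificate.

Finally, let $uv$ be an edge inside $U$ that neither endpoint has marked. It is live throughout, so at each time $t\in[r]$ both endpoints take the same default extension on it. As the edge is unmarked, this extension blocks no color of $S_t(u)$ for $u$ and no color of $S_t(v)$ for $v$. Lemma~\ref{lem:duality} gives $\pi_{uv}(S_t(u))\cap S_t(v)=\emptyset$.
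\end{proof}

\subsection{Part Three: Certificates for Random Inputs}

We use Br\`egman's bound on the permanent.

\begin{proposition}[\cite{Bre73}]\label{prop:bregman}
A $q\times q$ zero-one matrix with row sums $k_1,\dots,k_q\ge1$ has permanent at most $\prod_i(k_i!)^{1/k_i}$.
\end{proposition}

\begin{claim}\label{clm:avoid}
Let $S_1,\dots,S_r\subseteq[q]$ be pairwise disjoint, and let $S'_1,\dots,S'_r$ be proper subsets of $[q]$. A uniformly random permutation $\pi$ satisfies $\pi(S_t)\cap S'_t=\emptyset$ for all $t$ with probability at most $2^{-\sum_t|S_t||S'_t|/q}$.
\end{claim}
\begin{proof}
Let $f(k)=\log(k!)/k$. The inequality of arithmetic and geometric means gives $f(k)\le\log(k+1)-1$. Hence, for $1\le k<q$,
\[
f(k+1)-f(k)=\frac{\log(k+1)-f(k)}{k+1}\ge\frac1q .
\]
The probability in question is the permanent of the matrix of allowed pairs, divided by $q!=2^{qf(q)}$. A row in $S_t$ has sum $q-|S'_t|$, and every other row has sum $q$. Now apply Proposition~\ref{prop:bregman} together with $f(q)-f(q-|S'_t|)\ge|S'_t|/q$.
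\end{proof}

\begin{lemma}\label{lem:nocertificate}
If $r<\Delta/(900\sqrt{q\log q})$, then some input has no valid certificate.
\end{lemma}
\begin{proof}
Fix a certificate. For an edge $uv$ inside $U$, let $w_{uv}=\sum_t|S_t(u)||S_t(v)|/\sigma^2\le1$. Place each $u\in U$ independently in class $t$ with probability $|S_t(u)|/\sigma$. Then $w_{uv}$ is the probability that $u$ and $v$ are in the same class. By Lemma~\ref{lem:host}, the weights sum to at least $N\Delta/(100r)$. At most $2\sigma N\le N\Delta/(200r)$ edges are marked, so the unmarked edges have total weight at least $N\Delta/(200r)$.

Choose the permutations independently and uniformly at random. By Claim~\ref{clm:avoid}, the certificate is valid with probability at most $2^{-\sigma^2N\Delta/(200rq)}$.

There are at most $1+(rq)^\sigma(\Delta+1)^{2\sigma}\le q^{5\sigma}$ possibilities for the data at one vertex, and so at most $q^{5\sigma N}$ certificates. The expected number of valid ones is less than one provided that $\sigma\Delta>1000\,rq\log q$. This holds because $\sigma\Delta\ge\Delta^2/(800r)$ and $\Delta^2>900^2r^2q\log q$.
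\end{proof}

\subsection{Wrap-Up: Proof of Theorem~\ref{thm:dp}}

Suppose that $r=T+1$ is smaller than the claimed bound. Then $r\le\sqrt\Delta$, $q\le\Delta^2$ and $N\le\Delta^{4r}\le n$. A deterministic algorithm gives an $r$-local rule on $H$, as in Section~\ref{sec:prelim}. Lemmas~\ref{lem:certificate} and~\ref{lem:nocertificate} then contradict each other.

Now consider a randomized algorithm. To obtain the rule we needed correctness on one padded tree for each edge of $H$, under every choice of permutations. The number of these instances is at most
\[
N\Delta\,(q!)^{N\Delta}\le2^{\Delta^{8r}}<n .
\]
By a union bound, some assignment of random strings to the identifiers makes the algorithm correct on all of them. Fixing this assignment gives an $r$-local rule, and we reach the same contradiction. \qed

\section{A Polynomial Lower Bound for List Coloring}\label{sec:list}

We turn to Result~\ref{res:list}. We have not tried to optimize the exponent.

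\begin{theorem}\label{thm:list}
Let $c_0=10^{-4}$. Suppose that a deterministic $T$-round algorithm solves list coloring on all $n$-vertex forests of maximum degree at most $\Delta$, for lists of positive integers of some fixed size between $\Delta+1$ and $\Delta^{1+c_0}$. Then $T+1\ge\min\{\Delta^{c_0},\frac14\log_\Delta n\}$.
\end{theorem}

Assume that $r=T+1$ is smaller than this bound. We fix the parameters
\[
p:=\lceil\Delta^{(1+c_0)/8}\rceil,\qquad q:=p^8,\qquad g:=p^{1/46},\qquad K:=31r^6,\qquad\gamma:=1/r .
\]
A vertex can discard surplus colors. So we have an $r$-local rule on $H$ for lists of size exactly $q$.

In Part One we reduce to order types and state a mixing lemma. In Part Two we eliminate all $r$ rounds. What remains at each vertex is a random process, together with small \emph{costs} on its edges. In Part Three we show that two neighbors with similar processes cannot both have small costs on their common edge.

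\subsection{Part One: Order Types and the Mixing Lemma}

Two assignments of lists to a set of vertices have the same \emph{order type} if an increasing map of the colors takes one to the other. Fix a vertex $u$ and an order type on $B_r(u)$ with $k$ distinct colors. Assignments of this type correspond to $k$-sets of integers. Label each $k$-set by the rank of the output of $u$ within its list. There are finitely many pairs of a vertex and an order type. By Ramsey's theorem, there is an infinite set of integers on which all these labelings are constant.

Restricted to this set, the rule depends only on order types. We may therefore regard it as a correct rule for lists of \emph{rational} numbers that depends only on order types.

From now on we name the colors of each vertex by their ranks $1,\dots,q$. The colors common to two adjacent lists define an increasing partial matching $\pi$ from $[q]$ to $[q]$. Every increasing partial matching arises from some pair of lists.

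In this section, a \emph{$t$-view} of $u$ is an order type on $B_t(u)$. Each vertex has exactly one $0$-view. For $t<r$, a \emph{$(t+1)$-view of the edge} $uv$ is an order type on $B_t(u)\cup B_t(v)$. We need two facts.
\begin{enumerate}
\item[(F1)] Let $V$ be a $t$-view of $u$. Choose for each incident edge a $(t+1)$-view that extends $V$. Then some $(t+1)$-view of $u$ extends all of them.
\item[(F2)] If a $(t+1)$-view of $u$ and a $(t+1)$-view of $v$ extend the same $(t+1)$-view of $uv$, then they come from a common input.
\end{enumerate}
In each case, by the girth of $H$, the vertex sets involved intersect pairwise in the part on which the order types are assumed to agree. Realize that part by rational lists. Since the rationals are dense and have no endpoints, this realization extends separately to each of the sets.

A \emph{measure} is a nonnegative function $\Lambda$ on the nonempty subsets of $[q]$ whose total mass $|\Lambda|$ is at most one. We identify measures on singletons with vectors indexed by colors. Each measure below is given a \emph{price} $\alpha\in(0,1]$, and is supported on sets of size at most $1/\alpha$. Inequalities, minima and positive parts of measures are taken pointwise.

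\begin{lemma}[Mixing Lemma]\label{lem:mixing}
Let $\Omega=D_1\times\dots\times D_d$ be a product of finite nonempty sets. Suppose that each $\omega\in\Omega$ has costs $a_1(\omega),\dots,a_d(\omega)\ge0$ with sum at most $\beta$. Suppose also that it has measures $\Lambda^k_\omega$ of price $\alpha_k$, where $k$ ranges over at most $K$ indices.

Then there are a distribution $P$ on $\Omega$ and numbers $b_1,\dots,b_d$ with sum at most $\beta+2K\ln(q+1)/\gamma$ such that the following holds. For every $i\in[d]$ and $e\in D_i$, some distribution $P^*$ on $\{\omega:\omega_i=e\}$ satisfies
\begin{equation}\label{eq:mix}
\E_{P^*}[a_i]+\sum_k\alpha_k\,\Big|\big(\E_P[\Lambda^k]-(1+\gamma)\,\E_{P^*}[\Lambda^k]\big)_+\Big|\ \le\ b_i .
\end{equation}
\end{lemma}

The lemma says that a vertex can announce one distribution over its next views, and then nearly honor it whatever happens on any single edge. We defer its proof to Section~\ref{sec:mixing}.

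\subsection{Part Two: Eliminating the Rounds}

Identify $[q]$ with $[p]^8$ in lexicographic order. A \emph{level-$j$ block} is the set of colors with a given prefix of length $j$. It is an interval of size $\ell_j:=p^{8-j}$. Let $I_j(c)$ be the level-$j$ block that contains $c$. The \emph{checkpoints} are the levels $j\in\{1,2,3,5,6,7\}$. A \emph{schedule} $\tau$ assigns to each checkpoint $j$ a time $t_j\in[r]$, nondecreasing in $j$.

\paragraph{The Construction.} By downward induction on $t$, we attach to each $t$-view $V$ of each vertex a cost for each incident edge, and a collection of measures. Every measure is \emph{born} at some time and is defined at that time and all smaller times.

For $t=r$, all costs are zero. For $t<r$, let $D_i$ be the set of $(t+1)$-views of the $i$-th incident edge that extend $V$. Using (F1), identify each $\omega\in\prod_iD_i$ with one $(t+1)$-view of the vertex that extends all its entries. Apply Lemma~\ref{lem:mixing} to the costs and measures of these views, and call the resulting distribution $P_V$. The cost of $V$ on the $i$-th edge is $(1+\gamma)^2b_i$. Each measure born after time $t$ is defined at $V$ as its average under $P_V$.

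The measures, with their definitions at birth, are as follows. Here $s\in[r]$, and $j$ is a checkpoint.
\begin{enumerate}
\item \emph{Output.} The measure $\mu$ is born at time $r$ as the unit mass on the output color. Its price is $1$.

At a view $V$ and a checkpoint $j$, call a level-$j$ block $I$ \emph{heavy} if $\mu_V(I)\ge g^{-3}$. Call a level-$(j+1)$ block $I$ \emph{light} if $\mu_V(I)\le g^3/p$. There are at most $g^3$ heavy blocks.

\item \emph{Peaks.} The measure $\nu^{s,j}$ is born at time $s$ as the restriction of $\mu_V$ to the colors $c$ with $\mu_V(c)\ge g/\ell_j$. Its price is $1$.

\item \emph{Jumps.} The measure $J^{s,j}$ is born at time $s-1$ as $J^{s,j}_V(c)=\min\{\nu^{s,j}_V(c),1/\ell_j\}$. Its price is $1$.

\item \emph{Scattered sets.} The measure $\Sigma^{s,j}$ is born at time $s$ as the unit mass on the set
\[
\{c:\ \mu_V(c)\ge1/\ell_j\text{ and }I_j(c)\text{ is not heavy}\},
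\]
or as zero if this set is empty. The set has at most $\ell_j$ colors, of which at most $\ell_j/g^3$ lie in any one level-$j$ block. The price is $1/(2\ell_j)$.

\item \emph{Crossing sets.} For each schedule $\tau$, the measures $L^{\tau,j}$ and $R^{\tau,j}$ are born at time $t_j$, in the order $j=7,6,5,3,2,1$. Each is obtained from its \emph{predecessor} $\Lambda$ at the same view. The predecessor is $\mu$ for $j=7$. Otherwise it is the previous $L$-measure or $R$-measure, respectively. There are two operations.
\begin{itemize}
\item \emph{Hold.} Restrict $\Lambda$ to the sets that lie in a heavy level-$j$ block. Divide the price by $g^3$.
\item \emph{Spread.} For each heavy level-$j$ block, form a random set as follows. For each light level-$(j+1)$ block $I$ inside it, independently draw a set $S\subseteq I$ with probability $(p/g^3)\Lambda(S)$, and the empty set with the remaining probability. Take the union of these draws. The new measure is $g^{-3}$ times the sum of the laws of these unions, with the empty set discarded. Divide the price by $p$.
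\end{itemize}
For $j\in\{5,6,7\}$, the measure $L^{\tau,j}$ is obtained by Spread and $R^{\tau,j}$ by Hold. For $j\in\{1,2,3\}$, the roles are exchanged.
\end{enumerate}

To see that Spread is well defined, note the following property of $L^{\tau,j}$ and $R^{\tau,j}$. Every set in the support lies in a single level-$j$ block, and the sets inside a block $I$ have total mass at most $\mu_V(I)$. The measure $\mu$ has this property at level $8$. The property passes to coarser levels, and it is preserved by averaging, by Hold and by Spread. Hence the probabilities used in a light block sum to at most one. Also, Spread multiplies the size of a set by at most $p$, so the prices are legitimate. The total number of measures is at most $1+18r+12r^6\le K$.

By Lemma~\ref{lem:mixing}, the costs of a $0$-view sum to at most
\begin{equation}\label{eq:budget}
(1+\gamma)^{2r}\cdot r\cdot\frac{2K\ln(q+1)}{\gamma}\ \le\ 15Kr^2\ln(q+1).
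\end{equation}

\paragraph{What the Costs Pay For.} Two sets $S,S'$ \emph{conflict} under $\pi$ if $\pi$ matches a color of $S$ with a color of $S'$. Let $\conf{\Lambda}{\Lambda'}$ be the sum of $\Lambda(S)\Lambda'(S')$ over all conflicting pairs.

\begin{definition}[Safe pair]
Given $\pi$ and costs $a,a'$, a pair of measures $(\Lambda,\Lambda')$ with prices $\alpha,\alpha'$ is \emph{safe} if
\[
\conf{\Phi}{\Phi'}\le\frac{a}{\alpha}\,|\Phi'|+\frac{a'}{\alpha'}\,|\Phi|\qquad\text{for all }0\le\Phi\le\Lambda\text{ and }0\le\Phi'\le\Lambda'.
\]
\end{definition}

Call $\pi$ \emph{staggered} if there are digits $z_1,\dots,z_4\in[p]$ and integers $d_1,\dots,d_6$ such that $\pi$ consists of all pairs in $[p]^8\times[p]^8$ of the form
\[
(x_1,x_2,x_3,z_1,z_2,x_4,x_5,x_6)\ \longmapsto\ (z_3,\,x_1+d_1,\,x_2+d_2,\,\dots,\,x_6+d_6,\,z_4).
\]
Such a matching is increasing. For $j\in\{1,2,3\}$, it matches each level-$j$ block on the left into a single level-$(j+1)$ block on the right. For $j\in\{5,6,7\}$, it matches each level-$j$ block on the right into a single level-$(j+1)$ block on the left.

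\begin{lemma}\label{lem:invariant}
Fix an input, an edge $uv$ with matching $\pi$ from $u$ to $v$, and a time $t$. Let $V,V'$ be the $t$-views of $u,v$, and let $a,a'$ be their costs on $uv$. For all measures that are defined at time $t$:
\begin{enumerate}
\item[(a)] $(\mu_V,\mu_{V'})$ is safe;
\item[(b)] $(\Sigma^{s,j}_V,\Sigma^{s,j}_{V'})$ is safe;
\item[(c)] $\conf{J^{s,j}_V}{J^{s,j}_{V'}}\le2(a+a')/g$;
\item[(d)] $(L^{\tau,j}_V,R^{\tau,j}_{V'})$ is safe if $\pi$ is staggered.
\end{enumerate}
\end{lemma}

\begin{proof}
We use downward induction on $t$. For $t=r$, part (a) is the correctness of the rule. At any time, we can apply (a) to the masses of two matched colors $c,c'$. This gives $\mu_V(c)\mu_{V'}(c')\le a\,\mu_{V'}(c')+a'\mu_V(c)$, and hence
\begin{equation}\label{eq:either}
\mu_V(c)\le2a\quad\text{or}\quad\mu_{V'}(c')\le2a'.
\end{equation}

For $t<r$, let $e$ be the $(t+1)$-view of $uv$ in the given input. Draw $(t+1)$-views $W$ of $u$ and $W'$ of $v$ independently, from the two distributions $P^*$ that Lemma~\ref{lem:mixing} provides for $e$. By (F2), the induction hypothesis applies to every outcome $(W,W')$, with the same $\pi$. Let $\bar a,\bar a'$ be the expected costs of $W,W'$ on $uv$. Let $\delta,\delta'$ be the corresponding sums over $k$ in~\eqref{eq:mix}. Then
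\[
a\ge(1+\gamma)^2(\bar a+\delta),\qquad a'\ge(1+\gamma)^2(\bar a'+\delta').
\]
We first treat the measures born after time $t$, and then those born at time $t$.

\emph{Safe pairs stay safe.} Let $(\Lambda,\Lambda')$ be one of the pairs in (a), (b) or (d), and let $\Phi\le\Lambda_V$ and $\Phi'\le\Lambda'_{V'}$. Put $\Phi_1=\min\{\Phi,(1+\gamma)\E[\Lambda_W]\}$, and define $\Phi'_1$ likewise. Then $|\Phi-\Phi_1|\le\delta/\alpha$ and $|\Phi'-\Phi'_1|\le\delta'/\alpha'$.

We can write $\Phi_1=(1+\gamma)\E[\theta\Lambda_W]$ and $\Phi'_1=(1+\gamma)\E[\theta'\Lambda'_{W'}]$, where $\theta,\theta'$ are fixed functions from sets of colors to $[0,1]$. Apply safety to $\theta\Lambda_W$ and $\theta'\Lambda'_{W'}$, and take expectations. By independence,
\[
\conf{\Phi_1}{\Phi'_1}\le(1+\gamma)\Big(\frac{\bar a}{\alpha}|\Phi'_1|+\frac{\bar a'}{\alpha'}|\Phi_1|\Big).
\]
Moreover, $\conf{\Phi}{\Phi'}\le\conf{\Phi_1}{\Phi'_1}+\frac{\delta}{\alpha}|\Phi'|+\frac{\delta'}{\alpha'}|\Phi|$. The two inequalities give safety at time $t$.

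\emph{Part (c) persists.} Drop the superscripts and write $\ell=\ell_j\ge p\ge g$. All entries of $J_V$ and $J_{V'}$ are at most $1/\ell$. The mass by which $J_V$ exceeds $(1+\gamma)\E[J_W]$ is at most $\delta$, and similarly for $J_{V'}$. Therefore
\[
\conf{J_V}{J_{V'}}\le(1+\gamma)^2\,\frac{2(\bar a+\bar a')}{g}+\frac{\delta+\delta'}{\ell}\le\frac{2(a+a')}{g}.
\]

\emph{Part (c) at birth.} Here $s=t+1$. For a matched pair $(c,c')$, statement~\eqref{eq:either} holds for every outcome $(W,W')$. So its first alternative holds for all $W$, or its second holds for all $W'$. Put $c$ into a set $Y$ in the first case, and otherwise put $c'$ into a set $Y'$.

If $\nu_W(Y)>0$, then the cost of $W$ on $uv$ is at least $g/(2\ell)$. Since $\nu_W(Y)\le1$, we get $\E[\nu_W(Y)]\le2\ell\bar a/g$. Hence
\[
J_V(Y)\le\nu_V(Y)\le(1+\gamma)\,2\ell\bar a/g+\delta\le2\ell a/g,
\]
and likewise $J_{V'}(Y')\le2\ell a'/g$. Part (c) follows from $\conf{J_V}{J_{V'}}\le(J_V(Y)+J_{V'}(Y'))/\ell$.

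\emph{Part (b) at birth.} If the two sets conflict, then~\eqref{eq:either} shows that $a$ or $a'$ is at least the price $1/(2\ell_j)$. Safety follows, since $|\Phi|,|\Phi'|\le1$.

\emph{Part (d) at birth.} Suppose $j\in\{1,2,3\}$, so that $u$ holds and $v$ spreads. The other case is the same with $u$ and $v$ exchanged. Let $(\Lambda,\Lambda')$ be the pair of predecessors at $V,V'$, with prices $\alpha,\alpha'$. We already know that it is safe.

Let $\Phi\le L^{\tau,j}_V$ and $\Phi'\le R^{\tau,j}_{V'}$. Split $\Phi=\sum_I\Phi_I$ according to the at most $g^3$ heavy level-$j$ blocks $I$ of $V$. As $\pi$ is staggered, it matches $I$ into a single level-$(j+1)$ block $I'$. Let $\Phi'_I$ be the image of $\Phi'$ under $S'\mapsto S'\cap I'$, with the empty set discarded. By the definition of Spread, $\Phi'_I\le(p/g^6)\Lambda'\le p\Lambda'$. Apply safety to $\Phi_I$ and $\Phi'_I/p$, and multiply by $p$:
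\[
\conf{\Phi_I}{\Phi'}=\conf{\Phi_I}{\Phi'_I}\le\frac{a}{\alpha}|\Phi'|+\frac{pa'}{\alpha'}|\Phi_I| .
\]
Summing over $I$ gives safety with the new prices $\alpha/g^3$ and $\alpha'/p$.
\end{proof}

\subsection{Part Three: Neighbors of the Same Kind}

Fix a vertex. Start from its $0$-view $V_0$, and draw $V_{t+1}$ from $P_{V_t}$ for $t=0,\dots,r-1$. Let $C$ be the output on $V_r$. Then $\mu_t:=\mu_{V_t}$ is the conditional law of $C$ given $V_0,\dots,V_t$. For $s\in[r]$, a checkpoint $j$ and a schedule $\tau$, define the following events.
\begin{itemize}
\item $\mathsf{Jump}(s,j)$: $\mu_{s-1}(C)<1/\ell_j$ and $\mu_s(C)\ge g/\ell_j$.
\item $\mathsf{Scatter}(s,j)$: $1/\ell_j\le\mu_s(C)<g/\ell_j$, and $I_j(C)$ is not heavy at $V_s$.
\item $\mathsf{Regular}(\tau)$: for every checkpoint $j$, the block $I_j(C)$ is heavy and $I_{j+1}(C)$ is light at $V_{t_j}$.
\end{itemize}
Call the vertex \emph{early} if $\mu_0(c)\ge g/q$ for some color $c$.

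\begin{lemma}\label{lem:kinds}
If a vertex is not early, then one of these events has probability at least $1/K$.
\end{lemma}
\begin{proof}
Let $\mathsf{Crowd}(s,j)$ be the event that $\mu_s(C)<g/\ell_j$ and $I_{j+1}(C)$ is not light at $V_s$. At most $p/g^3$ level-$(j+1)$ blocks are not light, and each has $\ell_j/p$ colors. So this event has probability at most $g^{-2}<1/K$.

For each checkpoint $j$, let $t_j$ be the first time $t$ with $\mu_t(C)\ge1/\ell_j$. It exists because $\mu_r(C)=1$. It is positive because $\mu_0(C)<g/q\le1/\ell_j$. These times form a schedule $\tau$. If none of the events $\mathsf{Jump}(t_j,j)$, $\mathsf{Scatter}(t_j,j)$ and $\mathsf{Crowd}(t_j,j)$ occurs, then $\mathsf{Regular}(\tau)$ occurs.

The four families thus cover the probability space, and they contain at most $18r+r^6\le K$ events. One of them has probability at least $1/K$, and it is not a $\mathsf{Crowd}$ event.
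\end{proof}

The \emph{kind} of a vertex is ``early'' if it is early. Otherwise it is the name, with parameters, of one event given by Lemma~\ref{lem:kinds}. There are at most $K$ kinds.

\begin{lemma}\label{lem:expensive}
Let $u,v$ be neighbors of the same kind, and let $a,a'$ be the costs of their $0$-views on $uv$. Then $a+a'\ge g/(64K^2q)$.
\end{lemma}
\begin{proof}
The $0$-views do not depend on the input. So Lemma~\ref{lem:invariant} holds at time $0$, with the same measures and costs, for \emph{every} increasing partial matching $\pi$. We choose $\pi$ according to the kind. All measures below are taken at time $0$, and primes refer to $v$.

\emph{Early.} Let $\pi$ match one color of mass at least $g/q$ at $u$ with one such color at $v$. By~\eqref{eq:either}, $a+a'\ge g/(2q)$.

\emph{Kind $\mathsf{Jump}(s,j)$.} At time $s-1$ we have $\nu^{s,j}\le\mu_{s-1}$. So $J^{s,j}$ agrees with $\nu^{s,j}$ on every color with $\mu_{s-1}(c)<1/\ell_j$. At time $0$ it follows that $|J^{s,j}|\ge\Pr[\mathsf{Jump}(s,j)]\ge1/K$, at both vertices.

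Let $\pi$ be the partial map $c\mapsto c+d$, where $d$ is a uniformly random integer with $|d|<q$. Each pair of colors is matched with probability $1/(2q-1)$. Taking expectations in Lemma~\ref{lem:invariant}(c) gives $a+a'\ge g/(4K^2q)$.

\emph{Kind $\mathsf{Scatter}(s,j)$.} Write $\ell=\ell_j$ and $\Sigma=\Sigma^{s,j}$. On the event $\mathsf{Scatter}(s,j)$, the color $C$ belongs to the scattered set of $V_s$ and has mass less than $g/\ell$. Hence $\sum_S\Sigma(S)|S|\ge\ell/(gK)$, and the same holds for $\Sigma'$.

Write a color as $(x,y)$, where $x\in[q/\ell]$ is its level-$j$ block and $y\in[\ell]$ is its position in that block. Let $\pi$ be the increasing partial map $(x,y)\mapsto(x+d,y+d_x)$. Here $d$ and the $d_x$ are independent uniformly random integers with $|d|<q/\ell$ and $|d_x|<\ell$. Each pair of colors is matched with probability at least $1/(4q)$.

Fix sets $S,S'$ in the supports of $\Sigma,\Sigma'$, and let $X$ be the number of matched pairs in $S\times S'$. Condition on $\pi(c)=c'$ for some $c\in S$ and $c'\in S'$. The block of $c$ contributes at most $\ell/g^3$ to $X$. Any color of $S$ in another block is matched into $S'$ with probability at most $(\ell/g^3)/(2\ell-1)\le g^{-3}$. So the conditional expectation of $X$ is at most $2\ell/g^3$. By Jensen's inequality,
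\[
\Pr[X>0]=\sum_{c\in S,\,c'\in S'}\Pr[\pi(c)=c']\cdot\E\Big[\frac1X\ \Big|\ \pi(c)=c'\Big]\ \ge\ \frac{|S||S'|\,g^3}{8q\ell}.
\]
Therefore $\E\,\conf{\Sigma}{\Sigma'}\ge g\ell/(8K^2q)$. By Lemma~\ref{lem:invariant}(b), $\conf{\Sigma}{\Sigma'}\le2\ell(a+a')$ for every $\pi$. Thus $a+a'\ge g/(16K^2q)$.

\emph{Kind $\mathsf{Regular}(\tau)$.} Let $L$ be the measure $L^{\tau,1}$ of $u$, and let $R$ be the measure $R^{\tau,1}$ of $v$. Each results from three Hold and three Spread operations, so each has price $(pg^3)^{-3}$.

We follow the total mass of the sets containing a given color $c$ through the construction. Initially it is $\mu(c)$. It is averaged along with the measure. At checkpoint $j$, suppose that $I_j(c)$ is heavy and $I_{j+1}(c)$ is light. Then Hold leaves this mass unchanged, and Spread multiplies it by $p/g^6$. At time $0$ the mass is therefore at least $(p/g^6)^3\Pr[C=c\text{ and }\mathsf{Regular}(\tau)]$. Summing over $c$,
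\[
\sum_SL(S)|S|\ge\frac{p^3}{g^{18}K},\qquad\sum_{S'}R(S')|S'|\ge\frac{p^3}{g^{18}K}.
\]

Let $\pi$ be a random staggered matching, with independent uniform parameters $z_i\in[p]$ and $|d_i|<p$. Each pair of colors is matched with probability $p^{-4}(2p-1)^{-6}\ge1/(64p^{10})$.

A set $S$ in the support of $L$ lies in a single level-$5$ block, because its last Spread is at checkpoint $5$. So $\pi$ matches it into a single level-$4$ block. A set $S'$ in the support of $R$ has at most one color in each level-$4$ block. Indeed, its first Spread, at checkpoint $3$, joins singletons from different level-$4$ blocks, and later Spreads join sets from different blocks of coarser levels. Hence $S\times S'$ contains at most one matched pair, and $S,S'$ conflict with probability at least $|S||S'|/(64p^{10})$. By Lemma~\ref{lem:invariant}(d),
\[
(pg^3)^3(a+a')\ \ge\ \E\,\conf{L}{R}\ \ge\ \frac{1}{64K^2g^{36}p^4}.
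\]
Since $q=p^8$ and $p=g^{46}$, this says that $a+a'\ge p/(64K^2g^{45}q)=g/(64K^2q)$.
\end{proof}

\subsection{Wrap-Up: Proof of Theorem~\ref{thm:list}}

As $r<\Delta^{c_0}$, we have $K\le\sqrt\Delta$. By Lemma~\ref{lem:host}, at least $N\Delta/(100K)$ edges join two vertices of the same kind. By~\eqref{eq:budget}, the costs of all $0$-views sum to at most $15NKr^2\ln(q+1)$. So one of these edges has
\[
a+a'\le1500K^2r^2\ln(q+1)/\Delta .
\]
Together with Lemma~\ref{lem:expensive}, this gives
\[
g=O\big(K^4r^2\,(q/\Delta)\log q\big)=O\big(\Delta^{27c_0}\log\Delta\big).
\]
But $g=q^{1/368}\ge\Delta^{1/368}$ and $27c_0<1/368$. This is a contradiction for large $\Delta$. \qed

\subsection{Proof of Lemma~\ref{lem:mixing}: The Mixing Lemma}\label{sec:mixing}

For a distribution $P$, let $b_i(P)$ be the maximum over $e\in D_i$ of the minimum over $P^*$ of the left side of~\eqref{eq:mix}. We have to bound $\min_P\sum_ib_i(P)$.

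A \emph{test} $w$ assigns a number $w(k,S)\in[0,\alpha_k]$ to each index $k$ and each nonempty set $S$ of size at most $1/\alpha_k$. Write $w\cdot\Lambda_\omega=\sum_{k,S}w(k,S)\Lambda^k_\omega(S)$. The sum over $k$ in~\eqref{eq:mix} equals the maximum over tests of $\E_P[w\cdot\Lambda]-(1+\gamma)\E_{P^*}[w\cdot\Lambda]$. Exchanging this maximum with the minimum over $P^*$ by the minimax theorem, we get
\[
b_i(P)=\max_{e\in D_i,\ w}\Big\{\E_P[w\cdot\Lambda]+\min_{\omega:\,\omega_i=e}\big(a_i(\omega)-(1+\gamma)\,w\cdot\Lambda_\omega\big)\Big\}.
\]

Thus $\min_P\sum_ib_i(P)$ is the value of a zero-sum game in which the maximizer chooses a pair $(e_i,w_i)$ for each $i$. The strategy sets are compact, and the payoff is continuous and affine in $P$. By the minimax theorem again, it suffices to find a good reply to each mixed strategy of the maximizer. The payoff is a sum over $i$, so we may assume that the random pairs $(e_i,w_i)$ are independent.

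We reply with the law $P$ of $\omega:=(e_1,\dots,e_d)$. This $\omega$ is a candidate in each of the inner minima. With $Z=\sum_iw_i$, the expected payoff is therefore at most
\[
\beta+\E\big[(\E Z-(1+\gamma)Z)\cdot\Lambda_\omega\big]\ \le\ \beta+\sum_k\E\Big[\max_S\big(\E Z(k,S)-(1+\gamma)Z(k,S)\big)_+\Big].
\]

Fix $k$ and $S$. The variable $X=Z(k,S)/\alpha_k$ is a sum of independent variables with values in $[0,1]$. Let $\eta=\gamma/2$ and $y=(1+\gamma)\eta$. Since $\gamma\le1$, we have $1-e^{-y}\ge y-y^2/2\ge\eta$. Hence
\[
\E\exp\big(\eta(\E X-(1+\gamma)X)\big)\le\exp\big((\eta-(1-e^{-y}))\,\E X\big)\le1 .
\]
For a fixed $k$, the maximum above is over at most $(q+1)^{1/\alpha_k}$ terms, counting the term zero. By Jensen's inequality, its expectation is at most
\[
\alpha_k\cdot\frac1\eta\ln\big((q+1)^{1/\alpha_k}\big)=\frac{2\ln(q+1)}{\gamma}.
\]
Summing over the at most $K$ indices $k$ proves the lemma. \qed

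\begin{thebibliography}{99}\small

\bibitem{ACK19} S.~Assadi, Y.~Chen, and S.~Khanna. Sublinear algorithms for $(\Delta+1)$ vertex coloring. In \emph{SODA}, 2019.

\bibitem{BBBO24} A.~Balliu, T.~Boudier, S.~Brandt, and D.~Olivetti. Tight lower bounds in the supported LOCAL model. In \emph{PODC}, 2024.

\bibitem{BBHORS21} A.~Balliu, S.~Brandt, J.~Hirvonen, D.~Olivetti, M.~Rabie, and J.~Suomela. Lower bounds for maximal matchings and maximal independent sets. \emph{J. ACM}, 68(5), 2021.

\bibitem{BBKO22} A.~Balliu, S.~Brandt, F.~Kuhn, and D.~Olivetti. Distributed $\Delta$-coloring plays hide-and-seek. In \emph{STOC}, 2022.

\bibitem{BEG18} L.~Barenboim, M.~Elkin, and U.~Goldenberg. Locally-iterative distributed $(\Delta+1)$-coloring below Szegedy--Vishwanathan barrier, and applications to self-stabilization and to restricted-bandwidth models. In \emph{PODC}, 2018.

\bibitem{Ber16} A.~Bernshteyn. The asymptotic behavior of the correspondence chromatic number. \emph{Discrete Math.}, 339(11), 2016.

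\bibitem{Bra19} S.~Brandt. An automatic speedup theorem for distributed problems. In \emph{PODC}, 2019.

\bibitem{BCG22} S.~Brandt, Y.-J.~Chang, J.~Greb\'ik, C.~Grunau, V.~Rozho\v{n}, and Z.~Vidny\'anszky. Local problems on trees from the perspectives of distributed algorithms, finitary factors, and descriptive combinatorics. In \emph{ITCS}, 2022.

\bibitem{BFH16} S.~Brandt, O.~Fischer, J.~Hirvonen, B.~Keller, T.~Lempi\"ainen, J.~Rybicki, J.~Suomela, and J.~Uitto. A lower bound for the distributed Lov\'asz local lemma. In \emph{STOC}, 2016.

\bibitem{Bre73} L.~M.~Br\`egman. Some properties of nonnegative matrices and their permanents. \emph{Soviet Math. Dokl.}, 14, 1973.

\bibitem{CKP19} Y.-J.~Chang, T.~Kopelowitz, and S.~Pettie. An exponential separation between randomized and deterministic complexity in the LOCAL model. \emph{SIAM J. Comput.}, 48(1), 2019.

\bibitem{DP18} Z.~Dvo\v{r}\'ak and L.~Postle. Correspondence coloring and its application to list-coloring planar graphs without cycles of lengths 4 to 8. \emph{J. Combin. Theory Ser. B}, 129, 2018.

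\bibitem{FHK16} P.~Fraigniaud, M.~Heinrich, and A.~Kosowski. Local conflict coloring. In \emph{FOCS}, 2016.

\bibitem{FK26} M.~Fuchs and F.~Kuhn. Distributed $(\Delta+1)$-coloring in $O(\sqrt\Delta+\log^* n)$ rounds. arXiv:2610.16575, 2026.

\bibitem{GG24} M.~Ghaffari and C.~Grunau. Near-optimal deterministic network decomposition and ruling set, and improved MIS. In \emph{FOCS}, 2024.

\bibitem{GGL98} O.~Goldreich, S.~Goldwasser, and N.~Linial. Fault-tolerant computation in the full information model. \emph{SIAM J. Comput.}, 27(2), 1998.

\bibitem{HKMS16} D.~Hefetz, F.~Kuhn, Y.~Maus, and A.~Steger. Polynomial lower bound for distributed graph coloring in a weak LOCAL model. In \emph{DISC}, 2016.

\bibitem{KS26} S.~Khoury and A.~Schild. No truly sublogarithmic-round algorithm for distributed MIS in the LOCAL model. arXiv:2610.18215, 2026.

\bibitem{Lin92} N.~Linial. Locality in distributed graph algorithms. \emph{SIAM J. Comput.}, 21(1), 1992.

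\bibitem{Mar16} A.~S.~Marks. A determinacy approach to Borel combinatorics. \emph{J. Amer. Math. Soc.}, 29(2), 2016.

\bibitem{MT20} Y.~Maus and T.~Tonoyan. Local conflict coloring revisited: Linial for lists. In \emph{DISC}, 2020.

\bibitem{NS95} M.~Naor and L.~Stockmeyer. What can be computed locally? \emph{SIAM J. Comput.}, 24(6), 1995.

\end{thebibliography}

\appendix

\section{Proof of Lemma~\ref{lem:host}: The Host Graph}\label{app:host}

Take a random graph on $N=\Delta^{2r+2}$ vertices in which each edge is present independently with probability $\Delta/(2N)$.

Fix $K\le\sqrt\Delta$ and a partition of at least $N/2$ vertices into at most $K$ classes. By convexity, at least $N^2/(16K)$ pairs lie within a class. So the expected number of edges within classes is at least $N\Delta/(32K)$. By the Chernoff bound, there are fewer than $N\Delta/(64K)$ such edges with probability at most $\exp(-N\Delta/(256K))$. There are at most $(K+1)^N$ partitions for each $K$. For large $\Delta$, a union bound shows that with probability at least $3/4$ no $K$ and no partition fails.

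The expected number of cycles of length at most $2r+2$ is at most $\sum_{k\le2r+2}(\Delta/2)^k\le N$. The expected number of edges incident to a vertex of degree greater than $\Delta$ is at most $N\Delta e^{-\Delta/6}\le N$. By Markov's inequality, these two quantities sum to at most $4N$ with probability at least $1/2$.

Take a graph for which both events hold. Delete one edge from each short cycle, and all edges at vertices of degree greater than $\Delta$. The resulting graph $H$ has the required degree and girth. Every partition still has at least $N\Delta/(64K)-4N\ge N\Delta/(100K)$ edges within its classes. \qed

\end{document}
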